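\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{invariant}{Invariant}
\newcommand{\Reach}{\mathrm{Reach}}
\newcommand{\hash}{\mathrm{hash}}
\newcommand{\E}{\mathbb{E}}

\title{An External Memory Priority Queue with Optimal DecreaseKeys}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Jiang and Larsen gave an external memory priority queue in which Insert, DecreaseKey, Delete and ExtractMin each take expected amortized $O(\frac1B\log\frac NB/\log\log N)$ I/Os. We lower the cost of Insert and DecreaseKey to the sorting bound $O(\frac1B\log_{M/B}\frac NB)$ without slowing down the other two operations. The earlier queue with equally fast DecreaseKeys, due to Iacono, Jacob and Tsakalidis, pays a factor $M^{\varepsilon}$ on ExtractMin. We also prove two matching lower bounds for $B\ge\log^3N$ and $M\le N^{1-\varepsilon}$. First, some operation must cost $\Omega(\frac1B\log N/\log\log N)$ I/Os, even in the cell probe model. This replaces $\log B$ by $\log N$ in the bound of Eenberg, Larsen and Yu and closes the gap left by Jiang and Larsen in this range. Second, our DecreaseKey bound is optimal for comparison-based queues. As an application, for $B\ge\log^2|V|$ we compute single source shortest paths in undirected graphs with polynomially bounded integer weights in $O(|V|+\frac{|E|}{B}\log_{M/B}\frac{|V|}{B})$ I/Os.
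\end{abstract}

\section{Introduction}
A priority queue stores a set $S$ of at most $N$ \emph{entries} (key, priority) with distinct keys. We consider the following operations:
\begin{itemize}
\item Insert$(k,p)$: Add the entry $(k,p)$, where the key $k$ is not yet present.
\item DecreaseKey$(k,p)$: Replace the entry $(k,p')$ by $(k,\min(p,p'))$. The caller need not know $p'$, nor whether $p<p'$.
\item Delete$(k)$: Remove the entry with key $k$, if there is one.
\item ExtractMin$()$: Report an entry of smallest priority and remove it.
\end{itemize}
We call the first two operations \emph{updates} and the last two \emph{removals}. Updates are often far more frequent: Dijkstra's algorithm makes an update for every edge but a removal only for every vertex. In internal memory, the Fibonacci heap \cite{FT} exploits this by spending constant amortized time on an update and logarithmic time on a removal. We ask how far the two costs can be separated when the data lies on disk.

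\paragraph{External Memory Model.}
The model of Aggarwal and Vitter \cite{AV} has a memory of $M$ words and a disk made of blocks of $B$ words, where a word has $w=\Theta(\log N)$ bits. Reading or writing a block is one I/O, and computation in memory is free. We assume that $N\ge M$ and that $M/B$ exceeds a sufficiently large constant. Throughout,
\[
\sigma=\frac1B\log_{M/B}\frac NB
\]
denotes the cost per item of sorting $N$ items.

\paragraph{Priority Queues in External Memory.}
With only Insert and ExtractMin, amortized $O(\sigma)$ I/Os per operation suffice \cite{Arge,FJKT}. Kumar and Schwabe \cite{KS} supported all four operations in $O(\frac1B\log\frac NB)$ I/Os. Jiang and Larsen \cite{JL} saved a factor $\log\log N$ using randomization, for keys in $\{1,\dots,N\}$ and $M>B\log^{0.01}N$. Iacono, Jacob and Tsakalidis \cite{IJT} then brought updates down to $O(\sigma)$, but their removals lose a factor polynomial in $M$. Table~\ref{tab} lists these bounds.

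Eenberg, Larsen and Yu \cite{ELY} showed that some operation needs $\Omega(\frac1B\log B/\log\log N)$ I/Os. This matches \cite{JL} only when $B=N^{\Omega(1)}$. Jiang and Larsen left open whether a queue can attain this bound or a stronger lower bound holds.

\begin{table}[t]
\centering
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{lll}
\hline
 & Insert, DecreaseKey & Delete, ExtractMin\\
\hline
\cite{KS} & $\frac1B\log\frac NB$ & $\frac1B\log\frac NB$\\
\cite{JL}, expected & $\frac1B\log\frac NB/\log\log N$ & $\frac1B\log\frac NB/\log\log N$\\
\cite{IJT} & $\sigma$ & $\lceil M^{\varepsilon}\sigma\rceil\log_{M/B}\frac NB$\\
This paper, deterministic & $\sigma$ & $\sigma+\frac1B\log\frac NM$\\
This paper, expected & $\sigma$ & $\sigma+\frac1B\log\frac NM/\log\log N$\\
\hline
\end{tabular}
\caption{Amortized I/Os per operation, up to constant factors.}\label{tab}
\end{table}

\paragraph{Our Result.}
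One data structure achieves the best known bound for both kinds of operations.

\begin{theorem}\label{thm:main}
Suppose that keys are one-word integers and that priorities are comparable and occupy one word. There is a Las Vegas priority queue that performs
\begin{itemize}
\item Insert and DecreaseKey in expected amortized $O(\sigma)$ I/Os, and
\item Delete and ExtractMin in expected amortized $O(\sigma+\frac1B\log\frac NM/\log\log N)$ I/Os.
\end{itemize}
A deterministic variant has amortized bounds $O(\sigma)$ and $O(\sigma+\frac1B\log\frac NM)$, respectively.
\end{theorem}

Under the assumption $M>B\log^{0.01}N$ of \cite{JL} we have $\sigma=O(\frac1B\log\frac NB/\log\log N)$, so Theorem~\ref{thm:main} implies their main theorem. Updates become faster by a factor $\Theta(\log\frac MB/\log\log N)$. For example, when $B=N^{\varepsilon}$ and $M\ge B^2$, their cost drops from $O(\frac1B\log N/\log\log N)$ to $O(\frac1B)$.

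The cost of removals is essentially that of \cite{JL}. We show that this is unavoidable already for polylogarithmic block sizes, and that DecreaseKey cannot be improved further by a comparison-based queue.

\begin{theorem}\label{thm:lower}
Fix $\varepsilon>0$, and let $B\ge\log^3N$ and $M\le N^{1-\varepsilon}$. Consider any Las Vegas priority queue for keys in $\{1,\dots,N\}$.
\begin{enumerate}
\item[(a)] One of Insert, DecreaseKey and ExtractMin takes expected amortized $\Omega(\frac1B\log N/\log\log N)$ I/Os, even if the queue may compute arbitrarily on the bits of keys and priorities.
\item[(b)] If priorities can only be copied and compared, and Insert and ExtractMin take $N^{O(1)}$ I/Os, then DecreaseKey takes expected amortized $\Omega(\sigma)$ I/Os.
\end{enumerate}
\end{theorem}

The shortest path algorithm of \cite{KS} makes a removal for every edge, so cheap updates alone do not speed it up. For integer weights we reduce the number of removals and obtain the following.

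\begin{corollary}\label{cor:sssp}
Let $G=(V,E)$ be an undirected graph, given by adjacency lists, with positive integer weights bounded by $|V|^{O(1)}$. If $|V|\ge M$ and $B\ge\log^2|V|$, then single source shortest paths in $G$ can be computed deterministically in $O(|V|+\frac{|E|}B\log_{M/B}\frac{|V|}B)$ I/Os.
\end{corollary}

\paragraph{Related Work.}
Without DecreaseKey, insertions can be made as cheap as $O(1/B)$ I/Os \cite{BGI}. Cache-oblivious queues with DecreaseKey appear in \cite{BFMZ,CR} and in the arXiv version of \cite{IJT}, whereas ours needs to know $M$ and $B$. Partition-based heaps \cite{BIRW} and lazy B-trees \cite{RW} split the priorities into ranges that grow with the distance from the minimum, as one of our components does. Their DecreaseKey takes a pointer to the entry, and following such a pointer on disk costs a full I/O.

For shortest paths with general weights, \cite{JL} gives $O(|V|+\frac{|E|}B\log\frac{|V|}B/\log\log|V|)$ I/Os. The algorithm of \cite{IJT} also handles directed graphs and spends the sorting cost per edge, but its bound has a further $\log_{M/B}\frac{|E|}B+\frac{M^{\varepsilon}}B\log^2_{M/B}\frac{|E|}B$ I/Os per vertex. On sparse graphs the algorithms of Meyer and Zeh \cite{MZ03,MZ06} remain faster than ours.

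\section{Data Structure}
Like \cite{KS,JL}, we implement both updates by one operation Update$(k,p)$. It acts as Insert if $k$ is absent and as DecreaseKey otherwise.

\subsection{Previous Solution}
The queue of Jiang and Larsen is a tournament tree of degree $\log^{0.01}N$ over the keys. Operations travel down the tree as buffered signals. Every node has a compact filter of its keys, so a signal can be tested against a node without reading its entries. Signals that pass the test wait in a todo buffer. A signal pays $O(1/B)$ I/Os on each level, whether it comes from an update or from a removal.

We borrow the filters and todo buffers, but send only removals through the levels. An update just leaves a record in a store that is organized by priority and has fan-out $(M/B)^{\Omega(1)}$. As in \cite{IJT}, outdated records may linger. Removals are gathered into batches by age, as in a log-structured merge tree \cite{LSM}, and the batches clear outdated records from the front of the store before these are due.

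The difficulty is that any number of updates may change the front between two removals, so we cannot afford to keep filters for all of it. We build them on demand. A batch of $s$ removals builds a filter for $s$ further records, and it builds the next one only when those records have been used up.

\subsection{Our Data Structure}
It suffices to handle at most $2N$ operations on an initially empty queue. For a longer sequence we keep a log of the operations. After every $N$ of them we sort the log by key and time, read off $S$, and restart with $|S|$ updates. This adds $O(\sigma)$ amortized I/Os per operation.

\begin{definition}[Records and Tombstones]
An Update$(k,p)$ at time $\tau$ creates the \emph{record} $(p,k,\tau)$. Records are compared lexicographically, and all intervals refer to this order. A removal of key $k$ at time $\tau'$ creates the \emph{tombstone} $(k,\tau')$, which \emph{kills} all records $(p,k,\tau)$ with $\tau<\tau'$. A record that has not been killed is \emph{live}. The smallest live record of each key is \emph{valid}, and all other records are \emph{outdated}.
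\end{definition}

The valid records correspond exactly to the entries of $S$. Two live records with the same key are killed at the same moment, so an outdated record never becomes valid.

\paragraph{Parameters.}
Let $s_0=\Theta(M)$ be a small enough fraction of $M$. Let $m\ge4$ be an integer with $m=\Theta((M/B)^{1/4})$ and $m^2B\le s_0$. Put
\[
t=\min\{m,\lceil\sqrt{\log N}\rceil\},\qquad s_i=s_0t^i .
\]
Fix a prime $q\in(2^w,2^{w+1})$ and let $\pi(k)=(ak+b)\bmod q$ for uniformly random residues $a\neq0$ and $b$. A list is \emph{key-sorted} if it is sorted by $\pi(k)$. Define $\hash_i(k)=\lfloor\pi(k)s_{i+1}/q\rfloor$. This value is nondecreasing along a key-sorted list, and for $k\ne k'$,
\begin{equation}\label{eq:hash}
\Pr[\hash_i(k)=\hash_i(k')]\le\frac{\lceil q/s_{i+1}\rceil-1}{q-1}\le\frac1{s_{i+1}} .
\end{equation}

\paragraph{Tools.}
We use the following standard bounds for $n=O(N)$ items \cite{AV}. Sorting takes $O(1+n\sigma)$ I/Os, and selection by rank takes $O(1+n/B)$. For $d=O(\sqrt{M/B})$, in $O(d+n/B)$ I/Os one can merge $d$ sorted lists, or split a list stably into $O(d)$ consecutive ranges of at most $\lceil n/d\rceil$ items each. A \emph{plain queue} supports Insert and ExtractMin deterministically in amortized $O(\sigma)$ I/Os \cite{Arge,FJKT}.

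We also need to select records by priority and receive them in key order, without paying for a sort each time. The next lemma is proved in Section~\ref{sec:store}.

\begin{lemma}[Record Store]\label{lem:store}
An initially empty set $H$ that receives $O(N)$ records can be maintained deterministically with the following amortized costs.
\begin{itemize}
\item Adding a record takes $O(\sigma)$ I/Os.
\item For an interval $J=(x,y]$ and $n\le\infty$, Fetch$(J,n)$ returns a key-sorted list of the $n$ smallest records of $H\cap J$, or of all of them if there are fewer. It takes $O((s_0+z+\rho/t)/B)$ I/Os, where $z$ is the length of the list and $\rho$ is the number of records of $H$ that are at most $x$.
\item Directly after a Fetch, any sublist of its output can be discarded from $H$, for the cost of that Fetch plus $O(\sigma)$ I/Os per discarded record.
\end{itemize}
\end{lemma}

\paragraph{Components.}
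Time is divided into \emph{$i$-rounds}, one ending after every $s_i$-th removal. Thus an $(i+1)$-round consists of $t$ consecutive $i$-rounds, and a round may contain any number of updates. The data structure has these parts:
\begin{enumerate}
\item A record store $H$, and a plain queue $Q$ that holds copies of recently created records.
\item In memory, a \emph{cache} of at most $s_0$ live records with distinct keys, and the tombstones of the current $0$-round.
\item \emph{Thresholds} $\theta_0\le\theta_1\le\cdots$, all initially $+\infty$.
\item On each \emph{level} $i$, one \emph{batch} for every completed $i$-round of the current $(i+1)$-round. A batch is the key-sorted list of the $s_i$ tombstones of its round.
\item On each level $i$, a partition of $(\theta_i,\theta_{i+1}]$ into intervals called \emph{segments}. A segment is \emph{raw} or \emph{indexed}. An indexed segment has a \emph{todo list} of tombstones and a \emph{filter}, which is an array of $s_{i+1}$ bits. A batch may own one indexed segment of its level, called its \emph{anchor}.
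\end{enumerate}
To \emph{register} a record $(p,k,\tau)$ in the indexed segment of level $i$ that contains it means to set bit $\hash_i(k)$ of the filter. So a filter is a Bloom filter \cite{Bloom} with a single hash function. The records themselves stay in $H$.

\section{Invariants}
\begin{definition}[Reach]
For a batch $T$ of level $i$, $\Reach(T)$ is the right endpoint of the anchor of $T$. If $T$ has no anchor, then $\Reach(T)=\theta_{i+1}$.
\end{definition}

Four invariants hold between operations. All of them are trivial for the empty queue. The first two will show that the minimum can be found in $H$ at or below $\theta_0$.

\begin{invariant}[Store]
$H$ contains every valid record.
\end{invariant}

\begin{invariant}[Thresholds]
For every $i$, either $\theta_i=\theta_{i+1}$, or at the start of the current $i$-round at least $s_i$ valid records were at most $\theta_i$.
\end{invariant}

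The other two ensure that a killed record meets a tombstone before a threshold moves past it.

\begin{invariant}[Filters]
Every record of $H$ that lies in an indexed segment is registered there or has a copy in $Q$.
\end{invariant}

\begin{invariant}[Todo Lists]
Let $T$ be a batch of level $i$, and let $r\le\Reach(T)$ be a record of $H$ that is killed by a tombstone of $T$. Then $r$ is registered in an indexed segment $J$ of level $i$. Moreover, some tombstone that kills $r$ is in the todo list of $J$ or of a segment of level $i$ to the left of $J$.
\end{invariant}

A record $r\le\theta_i$ is within the reach of every batch of level $j\ge i$, but lies in no segment of level $j$. Hence Invariant 4 has the following consequence.

\begin{observation}\label{obs:clean}
No record $r\le\theta_i$ of $H$ is killed by a tombstone in a batch of level $i$ or higher.
\end{observation}

\section{Operations}
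The operations rely on three procedures:
\begin{itemize}
\item Apply$(T)$ finds a new anchor for the batch $T$ and sends its tombstones to todo lists.
\item Open$(J)$ discards the outdated records up to the end of segment $J$ and moves the threshold past $J$.
\item EndRound$(i)$ forms a new batch on level $i$ and uses the other two procedures to prepare the next $i$-round.
\end{itemize}
Apply and Open are called only within EndRound$(i)$, and only while level $i$ is \emph{ready}. By this we mean that
\begin{enumerate}
\item[(R1)] every tombstone belongs to a batch of level $i$ or higher,
\item[(R2)] $Q$ has no record that is at most $\theta_{i+1}$, and
\item[(R3)] all records of $H$ that are at most $\theta_i$ are valid.
\end{enumerate}
By (R2) and Invariant 3, all records of $H$ in indexed segments of a ready level are registered.

To \emph{route} a key-sorted list of tombstones on level $i$, we scan it in parallel with all filters of the level. Each tombstone $(k,\tau)$ is appended to the todo list of the \emph{leftmost} indexed segment whose bit $\hash_i(k)$ is set, if there is one. A todo list therefore consists of key-sorted runs, at most one for each routed list.

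\subsection{Update$(k,p)$ Operation}
We add the new record to $H$, to $Q$ and to the cache. If the cache now has two records with key $k$, the larger one leaves the cache. If it still has more than $s_0$ records, its largest record leaves.

\paragraph{Analysis.}
The new record is in $H$ and $Q$, and no existing tombstone kills it. No threshold or segment changes. Thus all invariants are preserved.

\subsection{Delete$(k)$ Operation and ExtractMin$()$ Operation}
Delete$(k)$ creates a tombstone in memory and drops the record with key $k$ from the cache, if there is one. If this ends a $0$-round, we call EndRound$(i)$ for the largest $i$ such that an $i$-round ends.

ExtractMin takes the smallest record $(p,k,\tau)$ of the cache, reports $(k,p)$, and calls Delete$(k)$. If the cache is empty, it reports that $S$ is empty and does not count as a removal.

\paragraph{Analysis.}
No record becomes valid, and the new tombstone is not yet in a batch. So the invariants are unaffected up to the call of EndRound.

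\subsection{Apply$(T)$ Procedure}
Here $T$ is a batch of level $i$ without an anchor. As long as the level has a raw segment, we take the leftmost one, $J=(x,y]$, and call Fetch$(J,s_i)$.
\begin{itemize}
\item If fewer than $s_i$ records are returned, $J$ becomes indexed and we continue. We call such a segment \emph{short}.
\item Otherwise let $y'$ be the largest record returned. The interval $(x,y']$ becomes an indexed segment and the anchor of $T$. The rest $(y',y]$ stays raw if $y'<y$, and we stop.
\end{itemize}
A new indexed segment starts with an empty todo list and an all-zero filter, and we register the returned records in it. Finally we route a copy of $T$.

\paragraph{Analysis.}
The level stays ready, Invariants 1 and 3 are preserved, and so is Invariant 4 for the other batches. When $T$ is routed, all segments up to $\Reach(T)$ are indexed. Suppose that $r\le\Reach(T)$ is in $H$ and is killed by a tombstone of $T$. By (R3) we have $r>\theta_i$, so $r$ lies in an indexed segment and is registered there. The tombstone is routed to this segment or to one further left. Hence Invariant 4 holds for $T$.

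\subsection{Open$(J)$ Procedure}
Here $J=(\theta_i,y]$ is the leftmost segment of level $i$, and it is indexed.
\begin{enumerate}
\item Merge the todo list of $J$ into a key-sorted list $L$, keeping only the latest tombstone of each key.
\item Call Fetch$((-\infty,y],\infty)$ and scan the result together with $L$. Discard from $H$ the records killed by $L$. Of the remaining fetched records, discard all but the smallest for each key.
\item Remove the segment $J$, set $\theta_i=y$, and route $L$.
\item If $J$ was the anchor of a batch $T$, call Apply$(T)$.
\end{enumerate}

\paragraph{Analysis.}
Let $r\le y$ be a killed record of $H$. By (R1) and Observation~\ref{obs:clean} for level $i+1$, it is killed by a batch of level $i$. Since $J$ is leftmost, every such batch has reach at least $y$. So Invariant 4 puts a tombstone killing $r$ in the todo list of $J$. A later tombstone with the same key also kills $r$, and hence $r$ is discarded. Together with Invariant 1 this shows that \emph{step 2 discards exactly the outdated records of $H$ that are at most $y$}. Thus Invariant 1 is preserved and the level stays ready. Invariant 3 is unaffected.

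Now consider a record $r>y$ that relied, in Invariant 4, on a tombstone in the todo list of $J$. Then $L$ contains a tombstone killing $r$. As $r$ is registered, step 3 sends this tombstone to the segment of $r$ or further left. So Invariant 4 continues to hold for every batch whose reach is unchanged. For the batch that lost its anchor, step 4 restores it.

\subsection{EndRound$(i)$ Procedure}
\begin{enumerate}
\item Merge the tombstones in memory with the batches of levels $0,\dots,i-1$, one level at a time, into a new batch $T$ of level $i$. Erase all batches and segments of these lower levels.
\item Extract from $Q$ all records that are at most $\theta_{i+1}$, and key-sort them. In one scan of the filters, register those that lie in indexed segments of level $i$.
\item Add $(-\infty,\theta_i]$ to level $i$ as a raw segment, set $\theta_i=-\infty$, and call Apply$(T)$.
\item While level $i$ has a segment and fewer than $s_i$ records of $H$ are at most $\theta_i$, call Open on the leftmost segment. This number of records is zero at first and is known after each Open.
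\item Set $\theta_j=\theta_i$ for all $j<i$. Replace the cache by the result of Fetch$((-\infty,\theta_0],s_0)$.
\end{enumerate}

\paragraph{Analysis.}
The records extracted in step 2 lie in no segment of a higher level, so Invariant 3 is preserved. The new raw segment does not affect Invariant 4 for the older batches, by Observation~\ref{obs:clean}. Level $i$ is ready when Apply$(T)$ is called, and this call establishes Invariant 4 for $T$.

We must check that the leftmost segment in step 4 is always indexed. Consider the most recent call of Apply. If it created no anchor, it left no raw segment. Otherwise its anchor lies to the left of all raw segments. That anchor still exists, since opening it would have caused another call of Apply. In both cases the leftmost segment is indexed.

Hence Invariants 1, 3 and 4 hold at the end. When the loop stops, either $\theta_i=\theta_{i+1}$, or by (R3) at least $s_i$ valid records are at most $\theta_i$. The lower levels have $\theta_j=\theta_{j+1}$, and the higher levels are unchanged. This gives Invariant 2. By (R3), the new cache consists of valid records.

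\section{Analysis}
We construct the record store first. We then prove that the queue is correct and count its I/Os, which gives Theorem~\ref{thm:main}. The application to shortest paths comes last.

\subsection{Record Store}\label{sec:store}
\begin{proof}[Proof of Lemma~\ref{lem:store}]
Put $b_l=s_0m^l$. We keep boundaries $-\infty=\gamma_{-1}<\gamma_0\le\gamma_1\le\cdots$, where initially $\gamma_l=+\infty$ for $l\ge0$. The interval $(\gamma_{l-1},\gamma_l]$ is \emph{tier} $l$. It is divided into $O(m^2)$ intervals called \emph{buckets}, whose endpoints and sizes are kept in a directory. A bucket of tier $l$ is created with at most $b_l$ records and may grow to $2b_l$. It is stored as a key-sorted list followed by an unsorted \emph{tail}. Each tier also has an unsorted \emph{buffer} of records that belong to this tier or a later one. Counting the buffered records too, we maintain
\begin{equation}\label{eq:tier}
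|H\cap(-\infty,\gamma_l]|\le3b_{l+2},\qquad\text{and}\qquad |H\cap(-\infty,\gamma_l]|\ge b_{l+2}\ \text{ if }\gamma_l<+\infty .
\end{equation}
In particular there are $O(1+\log_m(N/s_0))=O(B\sigma)$ nonempty tiers.

\medskip\noindent\textbf{Adding and flushing.}
A new record is appended to buffer $0$, whose last block is in memory. To \emph{flush} buffer $l$, we append its records above $\gamma_l$ to buffer $l+1$, and the others to the tails of their buckets. This takes $O(m^2)$ I/Os plus $O(1/B)$ per record. A bucket that now exceeds $2b_l$ records is cut, by sorting, into key-sorted buckets of between $b_l/2$ and $b_l$ records. Whenever a bucket is read, we first sort its tail and merge it into the list.

A record passes through $O(B\sigma)$ buffers and enters a tail at most once. At least half the records of a bucket that is cut entered this bucket through its tail. So a charge of $O(\sigma)$ per record pays for moving buffered records, sorting tails and cutting buckets. We ignore these costs below.

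\medskip\noindent\textbf{Rebuilding.}
We count the records added or discarded so far. When an operation makes this count reach or pass a multiple of $b_{l+2}$, we take the largest such $l\ge0$ and perform an \emph{$l$-rebuild}:
\begin{enumerate}
\item Flush buffers $0,\dots,l+1$ in order. Take all buckets of tiers $0,\dots,l$. Take further buckets of tier $l+1$ from the left, until we have at least $2b_{l+2}$ records or none remain.
\item Merge the taken buckets of each tier, and then merge the results in increasing order of tier.
\item For $j=l,\dots,0$, let $\gamma_j$ be the $2b_{j+2}$-th smallest record, or $+\infty$ if there is none, and split the list stably at $\gamma_j$.
\item Split each part stably into buckets of its tier. The part above $\gamma_l$ gives $O(m)$ buckets at the left end of tier $l+1$.
\end{enumerate}
Between operations, fewer than $b_{l+2}$ records have been added or discarded since $\gamma_l$ was last set, which proves \eqref{eq:tier}. Records are added one at a time, so the upper bounds in \eqref{eq:tier} also hold when a rebuild starts. So does the lower bound for $l+1$, by the choice of $l$. This lower bound shows that step 1 takes the $2b_{l+2}$ smallest records or all of $H$, and that $\gamma_l\le\gamma_{l+1}$ afterwards.

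Step 1 takes at most $3b_{l+2}$ records. The bounds on the list lengths in steps 2--4 form geometric series, so the rebuild costs $O(b_{l+2}/B)$. Summed over $l$, this is $O(\sigma)$ per added or discarded record.

Tier $l$ has $O(m^2)$ buckets after a rebuild of index at least $l$. Until the next such rebuild, at most $m$ rebuilds of index $l-1$ add $O(m)$ buckets each, and at most $b_{l+2}$ new records cause cuts that add $O(m^2)$ buckets. So the number of buckets remains $O(m^2)$.

\medskip\noindent\textbf{Fetching and discarding.}
For $l=0,1,\dots$ we flush buffer $l$ and read the directory of tier $l$. We also read the bucket containing $x$ when we come to it. We stop at the first $l$ such that $y\le\gamma_l$ or tiers $0,\dots,l$ contain at least $n$ records of $J$. If $l\ge1$, then $\gamma_{l-1}$ is finite, and each record up to $\gamma_{l-1}$ is at most $x$ or belongs to the output. By \eqref{eq:tier}, $b_{l+1}\le\rho+z$. Since $m\ge t$, in all cases
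\[
b_l\le s_0+(\rho+z)/t .
\]
The output lies in consecutive buckets that hold at most $z+4b_l$ records. We merge these buckets as in step 2, and obtain the output by a selection and a scan. By \eqref{eq:tier}, the intermediate lists for tiers up to $l-2$ have total length $O(b_l)$. The cost is therefore $O((z+b_l)/B+(l+1)m^2)=O((z+b_l)/B)$, as required. To discard records, we remove them from the merged list and distribute that list back to its buckets by reversing the merges, at the same cost.
\end{proof}

\subsection{Correctness}
\begin{theorem}[Correctness]\label{thm:correct}
Between operations, if $S$ is nonempty, then the smallest record of the cache is the smallest live record.
\end{theorem}
\begin{proof}
Let $r$ be the smallest live record. It is valid, and so it has been valid ever since its creation. The cache holds only live records, so it suffices to show that $r$ is in the cache.

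We first show that $r\le\theta_0$. If $\theta_0$ is finite, let $i$ be least with $\theta_i<\theta_{i+1}$, so that $\theta_i=\theta_0$. By Invariant 2, at least $s_i$ valid records were at most $\theta_0$ when the current $i$-round began. They have distinct keys and there have been fewer than $s_i$ removals since. Hence one of them is still live, and $r\le\theta_0$.

In the same way, at no moment of the current $0$-round were there $s_0$ live records below $r$ with distinct keys, because one of them would still be live. If $r$ was created before this round, it was in $H$ by Invariant 1, and so it was loaded into the cache. Otherwise it entered the cache when it was created. It did not leave the cache through an overflow, as that requires $s_0$ smaller live records with distinct keys. It did not leave for any other reason, because it is valid.
\end{proof}

\subsection{I/O-complexity}
The analysis of Open describes the discarded records without reference to the filters, and Theorem~\ref{thm:correct} does the same for the answers. By induction over the execution we get the following.

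\begin{observation}\label{obs:indep}
The answers, the sets $H$ and $Q$, the thresholds, the segments and the sets of registered records do not depend on $\pi$.
\end{observation}

\begin{theorem}[I/O complexity]\label{thm:io}
A sequence of $n_1$ updates and $n_2$ removals, with $n_1+n_2\le2N$, takes $O((n_1+n_2)\sigma+\frac{n_2}B\log_t\frac NM)$ I/Os in expectation.
\end{theorem}
\begin{proof}
Each record is added to $H$ and $Q$ once and leaves each of them at most once. Each EndRound inspects one further record of $Q$. These costs total $O((n_1+n_2)\sigma)$. All other I/Os occur in EndRound.

Fix a level $i$ and an $(i+1)$-round, and write $s=s_i$. Let $e<t$ be the number of calls of EndRound$(i)$ in this round. Let $D$ be the number of records that these calls discard from $H$, and $F$ the number that they extract from $Q$. We claim that their remaining expected cost is
\begin{equation}\label{eq:round}
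O\bigl(es/B+(D+F)\sigma\bigr).
\end{equation}
This implies the theorem. Indeed, $D+F$ sums to at most $2n_1$ over all levels and rounds. On each level $es$ sums to at most $n_2$, and only $O(1+\log_t\frac NM)$ levels are ever used.

\medskip\noindent\textbf{Number of segments and calls.}
Each EndRound adds one raw segment, and each short segment uses up a raw one. So at most $e$ short segments are created, and at most $e$ segments are raw or short at any time. There are at most $e$ batches, and hence never more than $2t$ segments.

An anchor contains $s$ records when it is created and loses none before it is opened. Suppose that one EndRound opens $a$ anchors and discards $d$ records. Before its last Open, the segments opened so far had held at least $(a-1)s$ records, and fewer than $s$ of these remained. Thus $a\le2+d/s$.

It follows that at most $2e+D/s$ anchors are opened, and that Apply is called at most $3e+D/s$ times. The numbers of indexed segments created, of Opens, of Fetches and of routed lists are all $O(e+D/s)$. Let $R_J$ be the number of records ever registered in segment $J$. At most $s$ of them are registered when $J$ is created and the others come from $Q$. Therefore
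\[
\sum_JR_J=O(\Lambda),\qquad\text{where }\Lambda=es+D+F .
\]

\medskip\noindent\textbf{Batches and filters.}
Steps 1 and 5 of EndRound cost $O(s/B)$, by a geometric sum. The filters of the level have at most $2t\cdot ts=O(s\log N)$ bits in total, so scanning them in parallel costs $O(s/B+t)=O(s/B)$. Hence step 2 costs $O(es/B+F\sigma)$ over all calls, building a filter costs $O(s/B)$, and routing $n$ tombstones costs $O((s+n)/B)$.

\medskip\noindent\textbf{Fetches.}
The Fetch in Open$(J)$ has $\rho=0$ and returns at most $s+R_J$ records. These outputs have total length $O(\Lambda)$. A Fetch in Apply returns at most $s$ records, and its $\rho$ counts records of two kinds.

The first kind are the records up to $\theta_i$. There are none if Apply is called from step 3 of EndRound, and otherwise they were all just fetched by the calling Open. One Apply makes at most $t$ Fetches, so these records contribute $O(t\Lambda)$ to the sum of all $\rho$.

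The second kind are records registered in an indexed segment $J$ to the left of the fetched interval. The Fetch creates a new segment to the right of $J$, which cannot be removed before $J$ is. At most $2t$ segments exist at once, so at most $2t$ Fetches count the records of $J$. These contribute at most $2t\sum_JR_J=O(t\Lambda)$.

By Lemma~\ref{lem:store}, all Fetches together cost $O(\Lambda/B)$.

\medskip\noindent\textbf{Todo lists.}
The calls of Apply route at most $3es+D$ tombstones. The list $L$ routed by Open$(J)$ has distinct keys. Each of them is among the at most $s_{i+1}$ keys of the level's batches, and has its bit set in the filter of $J$. At most $R_J$ of them are keys of records registered in $J$. By \eqref{eq:hash} and Observation~\ref{obs:indep}, any other key of these batches has its bit set with probability at most $R_J/s_{i+1}$. Thus $\E|L|\le2R_J$. The expected number of routed tombstones is therefore $O(\Lambda)$, and routing them costs $O(\Lambda/B)$.

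It remains to pay for merging the runs in step 1 of Open. If $D\le ts$, a todo list has $O(t)$ runs, so the expected cost is $O(\Lambda/B)$. If $D>ts$, then $\Lambda=O(D+F)$, and we can afford to sort any todo list with too many runs. Such a list has at most $3es+D=O(N)$ tombstones, since only Apply increases the total length of the todo lists. The expected cost of these sorts is $O((D+F)\sigma)$. This proves \eqref{eq:round}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We have $\log t=\Theta(\min\{\log\frac MB,\log\log N\})$, so the randomized bounds follow from Theorems~\ref{thm:correct} and~\ref{thm:io}. For the deterministic variant take $t=2$ and $\pi(k)=k$. Randomness was used only to bound $|L|$, and now $|L|\le s_{i+1}=2s$ always holds. Over $O(e+D/s)$ Opens this is again $O(\Lambda)$.
\end{proof}

\subsection{Shortest Paths}
We follow Kumar and Schwabe \cite{KS}. Dijkstra's algorithm relaxes edges without testing whether the other endpoint is settled, and a second queue schedules Deletes that cancel the superfluous updates. We schedule two Deletes for each weight class at a vertex, rather than working edge by edge. Classes of weights within a factor two are also used in \cite{MZ03}.

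\begin{proof}[Proof of Corollary~\ref{cor:sssp}]
The main queue is the deterministic queue of Theorem~\ref{thm:main} with $N=|V|$. It initially holds the source with priority $0$. The second queue is a plain queue of pairs (time, vertex). While the main queue is nonempty, we read its minimum entry $(v,p)$ from the cache and do the following.
\begin{itemize}
\item If the smallest pair $(\tau,x)$ of the second queue has $\tau\le p$, remove it and call Delete$(x)$.
\item Otherwise extract $v$ and settle it with $d(v)=p$. For each edge $vu$, of weight $\omega$, call Update$(u,p+\omega)$. For each integer $a$ such that some edge at $v$ has weight in $[2^a,2^{a+1})$, add $(p+2^a,v)$ and $(p+2^{a+1},v)$ to the second queue.
\end{itemize}
The value $p$ never decreases, and only settled vertices are deleted. So this is Dijkstra's algorithm for as long as no vertex is extracted twice.

Consider the first repeated extraction, of a vertex $v$. Its priority is $d(u)+\omega$, where $u$ was settled after $v$ and the edge $uv$ has weight $\omega\in[2^a,2^{a+1})$. We have $0\le d(u)-d(v)\le\omega$. Put $\tau=d(v)+2^a$ if $d(u)-d(v)<2^a$, and $\tau=d(v)+2^{a+1}$ otherwise. In both cases $d(u)<\tau\le d(u)+\omega$. Hence the pair $(\tau,v)$ is processed after $u$ is settled and before the repeated extraction. Its Delete cancels the update made by $u$, a contradiction.

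Reading the adjacency lists costs $O(|V|+|E|/B)$ and the updates cost $O(|E|\sigma)$. There are $O(|V|\log|V|)$ other queue operations. Each costs $O(\frac1B\log|V|)$, for a total of $O(|V|)$.
\end{proof}

\section{Lower Bounds}
We now prove Theorem~\ref{thm:lower}. For part (a) we use the cell probe model of \cite{ELY}: the memory holds $Mw$ arbitrary bits, a block holds $Bw$ arbitrary bits, and addresses have $w$ bits.

We adapt the tree-shaped input of \cite{ELY} and their way of charging I/Os to tree nodes, which goes back to the information transfer method \cite{PD}. In their input, deleted keys almost never match inserted ones. We instead plant matches for every level of the tree. An error-free queue must carry the planted keys forward in full. It cannot tell which keys are planted, and so it must carry a constant fraction of all keys, at $\Omega(\log N)$ bits each.

\subsection{Hard Distribution}
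Let $\beta=\lceil\log^2N\rceil$ and $h=\lfloor\frac\varepsilon2\log_\beta N\rfloor=\Theta(\log N/\log\log N)$, so that $M\beta^h\le N^{1-\varepsilon/2}$. Key $k$ is in \emph{class} $j\in\{0,\dots,h+1\}$ when its priority is $jN+k$. We first insert all $N$ keys in class $h+1$. After that we use three kinds of steps:
\begin{itemize}
\item Lower$(k,j)$ is a DecreaseKey of $k$ to class $j$.
\item Reset$(k)$ decreases $k$ to class $0$, extracts it, and inserts it in class $h+1$.
\item Collect$(j)$ repeatedly extracts the minimum. A key of class $j$ is reported and inserted in class $h+1$. The first entry of a higher class is inserted again unchanged, and this ends the step.
\end{itemize}

We execute $\lceil N/(hM\beta^h)\rceil$ complete $\beta$-ary trees of height $h$, one after another. A leaf executes $M$ \emph{groups}, each consisting of $2h$ Resets. A node $v$ of height $j\ge1$ has a matrix $Y_v$ of independent uniform keys, with $M\beta^{j-1}$ rows and $16\beta$ columns. It lowers all keys of $Y_v$ to class $j$, executes its children in order, and ends with Collect$(j)$. Each child of $v$ contains $M\beta^{j-1}$ groups, and we associate the $i$-th of them with row $i$ of $Y_v$.

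The keys of each group are chosen as follows, independently given the matrices. A uniformly random injection assigns one of the $2h$ positions to each of the $h$ proper ancestors of the leaf. The position of ancestor $v$ receives the key in a uniformly random column of the associated row of $Y_v$. The other positions receive independent uniform keys.

Let $G$ be the total number of groups. Then $hG=\Theta(N)$, and the sequence has $O(N)$ operations. It is legal for every choice of keys in the matrices and groups. By induction, a node of height $j$ starts with no key in a class up to $j$. When it ends, every key that was lowered or reset during its execution is in class $h+1$, and all other keys are unchanged. This gives the following.

\begin{observation}\label{obs:collect}
For every choice of keys, the Collect of $v$ reports exactly those keys of $Y_v$ that are neither lowered nor reset during the execution of its children.
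\end{observation}

\subsection{Planted Keys Are Hard to Locate}
Let $Y$ be a $g\times16\beta$ matrix of independent uniform keys. Draw a $g\times r$ matrix $X$ as follows. For each row $i$ choose $Z_i\in\{1,\dots,r\}$ and $I_i\in\{1,\dots,16\beta\}$ uniformly and independently, and put $X_{i,Z_i}=Y_{i,I_i}$. All other entries of $X$ are independent uniform keys. Note that $X$ by itself is uniform. Let $\delta=2^{-12}$ and $n=\lfloor16\beta\delta\rfloor$.

\begin{lemma}\label{lem:guess}
Let $f$ be a function of $Y$ with at most $2^\lambda$ values. Let $W$ be a set of at most $\delta gr$ positions that is determined by $X$ and $f(Y)$. Then $W$ contains at least $g/2$ of the positions $(i,Z_i)$ with probability at most $2^{\lambda/n-g}$.
\end{lemma}

The proof removes the advice $f(Y)$ by playing many instances, a technique from \cite{IK,ACDW}.

\begin{proof}
Let $p$ be the probability of success. Draw $Y$ once, and then draw $n$ triples $(X,Z,I)$ independently given $Y$. By Jensen's inequality, all $n$ trials succeed with probability at least $p^n$. We show that if $f(Y)$ is replaced by any fixed value, then all trials succeed with probability at most $2^{-gn}$. A union bound then gives $p^n\le2^{\lambda-gn}$, as required.

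Consider one trial and condition on the earlier triples. They reveal fewer than $n$ entries in each row of $Y$, and the other entries remain independent and uniform. Call row $i$ \emph{old} if $I_i$ is a revealed column. The rows are old independently, each with probability at most $\delta$.

Now condition also on $I$ and $X$, which fixes $W$. A row of $X$ that is not old is uniform whatever the value of $Z_i$. So the $Z_i$ of these rows are still independent and uniform. The number of such rows with $(i,Z_i)\in W$ is thus a sum of independent indicators with mean at most $|W|/r\le\delta g$.

Success requires this number, or the number of old rows, to be at least $g/4$. By the Chernoff bound, each of the two events has probability at most $(4e\delta)^{g/4}\le4^{-g}$. So the trial succeeds with conditional probability at most $2^{-g}$.
\end{proof}

\subsection{The Cost of the Slowest Operation}
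\begin{proof}[Proof of Theorem~\ref{thm:lower}(a)]
Suppose that the expected number of I/Os on the hard distribution is at most $\eta h^2G/B$. We derive a contradiction for a small enough constant $\eta>0$ and large $N$. This suffices, since $h^2G=\Theta(Nh)$. By fixing its coins, we may assume that the queue is deterministic and always correct.

\medskip\noindent\textbf{Choosing a node.}
Let $c$ be a node with parent $v$. Let $g_c$ be the number of groups in $c$ and $a_c$ the number of I/Os during $c$. Let $u_c$ be the number of blocks that are accessed both during $c$ and during the rest of $v$. Then $\sum_cg_c=hG$, and every I/O is counted in at most $h$ of the $a_c$.

A block counted in $u_c$ has two consecutive accesses during $v$, exactly one of them during $c$. Such a pair of accesses determines $v$ and leaves at most two choices for $c$. Hence $\sum_c(u_c+a_c/h)$ is at most three times the number of I/Os, and some $c$ has $\E[u_c+a_c/h]\le3\eta hg_c/B$. Fix this $c$ and its parent $v$, and write $g=g_c\ge M$ and $Y=Y_v$. With probability at least $3/4$,
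\begin{equation}\label{eq:cheap}
u_c\le12\eta hg/B\qquad\text{and}\qquad a_c\le12\eta h^2g/B .
\end{equation}

Call a position in a group of $c$ \emph{free} unless it is assigned to an ancestor other than $v$. Each group has $r=h+1$ free positions. Their keys form a $g\times r$ matrix $X$, and $(X,Y,Z,I)$ is distributed as in Lemma~\ref{lem:guess}. Call row $i$ \emph{visible} if, during the children of $v$, the key $X_{i,Z_i}$ is never lowered and is reset only at free positions of $c$.

The $i$-th group of some other child picks column $I_i$ with probability at most $1/16$. Apart from this, the key equals one of the $O(hM\beta^h)=o(N)$ other keys involved with probability $o(1)$. So a row fails to be visible with probability at most $1/8$. By Markov's inequality, at least $g/2$ rows are visible with probability at least $3/4$.

Call an outcome \emph{good} if this event and \eqref{eq:cheap} both hold. Fix all random choices other than $X,Y,Z,I$ so that the outcome is good with probability at least $1/2$. The state at the start of $v$ is now fixed. The steps within $c$ depend only on $X$, and the other steps within $v$ depend only on $Y$. Every pair of matrices $(X,Y)$ defines a legal input, whether or not it has positive probability.

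\medskip\noindent\textbf{Transcripts.}
The \emph{transcript} of $(X,Y)$ is the tuple $\Pi=(A,A',\Pi_1,\Pi_2)$, where
\begin{itemize}
\item $A$ is the set of addresses accessed during $c$;
\item $A'\subseteq A$ consists of those that are accessed again during $v$, after $c$;
\item $\Pi_1$ gives, at the start of $c$, the memory and the addresses and contents of those blocks of $A$ that were accessed earlier during $v$;
\item $\Pi_2$ gives, at the end of $c$, the memory and the contents of the blocks in $A'$.
\end{itemize}
Observe that $A$ and $Y$ determine $\Pi_1$, and that $A$, $A'$, $\Pi_1$ and $X$ determine $\Pi_2$. Since $g\ge B\ge\log^3N$, on good outcomes $(a_c+1)w=o(g)$, and so $(A,A')$ takes only $2^{o(g)}$ values. On good outcomes the entire transcript can be encoded in
\[
\lambda=O(Mw+\eta hgw)+o(g)=O(\eta gr\log N)
\]
bits, where the implied constant does not depend on $\eta$.

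Suppose that $(X,Y)$ and $(X',Y')$ have the same transcript, and run the queue on $(X',Y)$. At the start of $c$, the memory and the blocks in $A$ are the same as on $(X',Y')$, because each is given by $\Pi_1$ or is unchanged since the start of $v$. So $c$ runs exactly as on $(X',Y')$. At the end of $c$, the runs on $(X',Y)$ and $(X,Y)$ therefore agree on the memory and on all blocks outside $A\setminus A'$. The run on $(X,Y)$ avoids $A\setminus A'$ for the rest of $v$. Hence the two runs coincide from then on until $v$ ends, and the Collect of $v$ reports the same keys in both.

Define the \emph{core} of a transcript as the set of keys that occur in $X'$ for every pair $(X',Y')$ with that transcript. It has at most $gr\le N^{1-\varepsilon/2}$ keys. Let row $i$ be visible on $(X,Y)$. The key $X_{i,Z_i}$ occurs in $Y$ and is reset, so it is not reported on $(X,Y)$. Then it is not reported on $(X',Y)$ either. By visibility and Observation~\ref{obs:collect}, it must occur in $X'$. Thus this key is in the core.

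\medskip\noindent\textbf{The contradiction.}
Let $W$ be the set of positions at which $X$ has a key from the core of $\Pi$. We have shown that on a good outcome $W$ contains at least $g/2$ of the positions $(i,Z_i)$.

First consider good outcomes with $|W|>\delta gr$. Since $X$ is uniform, more than $\delta gr$ of its entries lie in a fixed core with probability at most $2^{gr}N^{-\varepsilon\delta gr/2}$. A union bound over the $2^\lambda$ transcripts shows that these outcomes have probability $o(1)$ when $\eta$ is small enough.

Next consider good outcomes with $|W|\le\delta gr$. Fix a value of $(A,A')$. Let $f(Y)$ be the string $\Pi_1$ determined by $A$ and $Y$, or a default string if this has more than $\lambda$ bits. On the good outcomes with this value of $(A,A')$, the pair $(X,f(Y))$ determines $\Pi$ and hence $W$. We extend this map by the empty set wherever it is undefined or gives more than $\delta gr$ positions, and apply Lemma~\ref{lem:guess}. We have $\lambda/n=O(gh/\log N)=o(g)$. Summing over $(A,A')$, these outcomes have probability at most $2^{o(g)-g}=o(1)$.

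So an outcome is good with probability $o(1)$, a contradiction.
\end{proof}

\subsection{The Cost of DecreaseKey}
Part (b) follows from a counting argument in the style of \cite{AV}.

\begin{proof}[Proof of Theorem~\ref{thm:lower}(b)]
Let $t_D$ be the expected amortized cost of DecreaseKey. We insert the keys $1,\dots,N$, perform $u$ DecreaseKeys, and extract all entries. Here $u$ is a power of $N$ so large that the amortized costs of the Inserts and ExtractMins total $o(u/B)$. If the $\tau$-th operation has key $k$, its priority is $k+1/(\tau+1)$.

First let the DecreaseKeys go through the keys cyclically. Any $2M$ consecutive ones supply $2M$ priorities that must all be retained, so at least $M$ priorities are written to disk during them. Hence $t_D=\Omega(1/B)$.

Now let their keys be independent and uniform. We regard the arrival of every $B$ consecutive priorities as reading one more block. After fixing the coins, at least half of the $N^u$ key sequences are handled in at most $\ell$ steps, for some $\ell=O(ut_D)$.

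Name each priority by the number of the operation that supplied it. A \emph{schedule} describes where these names are, using $3M$ memory slots. Each of its $\ell$ steps reads the next input block into $B$ slots, reads a disk block into $B$ slots, or writes $B$ slots to a disk block. Every run of at most $\ell$ steps has a schedule whose slots always include the priorities that are in memory. If blocks are numbered in order of first use, there are at most $\bigl(3\ell\binom{3M}B\bigr)^\ell$ schedules. In each schedule, at most $3MB\ell$ pairs of names are ever in memory together.

The priority reported for key $k$ must be joined to every other priority of $k$ by an increasing chain of comparisons. Otherwise some order consistent with all comparisons would make the answer wrong. Such a chain stays within $(k,k+1)$. So the compared pairs contain a forest with $u$ edges whose components are the sets of priorities of the individual keys. Each component contains one Insert, and thus the forest determines the key sequence. Therefore
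\[
\frac{N^u}2\le\left(3\ell\binom{3M}B\right)^{\ell}\binom{3MB\ell}u .
\]
If $\ell\ge\frac uB\log N$, then $\ell=\Omega(u\sigma)$. Otherwise the last factor is at most $(3eM\log N)^u\le N^{(1-\varepsilon/2)u}$, and $\log\bigl(3\ell\binom{3M}B\bigr)=O(B\log\frac MB)$ because $B\ge\log N$. Taking logarithms again gives $\ell=\Omega(u\sigma)$. Hence $t_D=\Omega(\sigma)$.
\end{proof}

\section{Conclusion and Discussion}
Supporting DecreaseKey in external memory does slow a priority queue down, but the whole slowdown can be placed on the removals, while updates run at the cost of sorting. For $B\ge\log^3N$ and $M\le N^{1-\varepsilon}$, the slowest operation of the best comparison-based queue costs $\Theta(\sigma+\frac1B\log N/\log\log N)$ I/Os.

Several questions remain. Our lower bounds do not cover smaller blocks. Some restriction on $B$ is needed for Theorem~\ref{thm:lower}(a), since a plain queue together with an array of the current priorities performs every operation in $O(1+\sigma)$ amortized I/Os. We do not know whether a deterministic queue can save the factor $\log\log N$ on removals, or whether Insert can take $O(1/B)$ I/Os as in \cite{BGI} while the other bounds are kept. It would also be interesting to extend Corollary~\ref{cor:sssp} to arbitrary weights.

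\end{document}
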